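\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rL}{\mathord{\text{\rm L}}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\Ad}{\operatorname{Ad}}
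\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\op}{{\text{\rm op}}}
\newcommand{\bt}{\beta^{(2)}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bk}{\mathbf{k}}

\begin{document}

\begin{center}
{\LARGE\bf\boldmath Higher cohomology and the uniqueness of \vspace{0.5ex}\\ Cartan subalgebras in a II$_1$ factor}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Popa and Vaes conjectured that if a group $\Gamma$ has a nonzero $\ell^2$-Betti number, in any degree, then all its group measure space II$_1$ factors have a unique Cartan subalgebra. We prove results towards this conjecture that hold in every degree. We show that all $\ell^2$-Betti numbers of an inner amenable group vanish. For weakly amenable groups, and for compact actions of arbitrary groups, we deduce a local form of the conjecture. In these two cases, a finite nonzero $\ell^2$-Betti number forces the fundamental group of the factor to be countable. For weakly amenable groups we also prove the global statement with bounded cohomology in place of $\ell^2$-cohomology. The conjecture itself is not settled here.
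\end{abstract}

\section{Introduction and main results}

Let $\Gamma \actson X$ be a free ergodic probability measure preserving (pmp) action of a countable group. Put $A = \rL^\infty(X)$ and $M = A \rtimes \Gamma$. The inclusion $A \subset M$ determines the orbit equivalence relation and therefore, by Gaboriau's theorem \cite{Ga01}, the $\ell^2$-Betti numbers $\bt_n(\Gamma)$. To recover these numbers from $M$ alone, one has to recognize $A$ among all Cartan subalgebras of $M$, i.e.\ among the maximal abelian subalgebras whose normalizer generates $M$. The Cartan subalgebra is essential here: the isomorphism $\rL\F_2 \cong \rL\F_3$ announced in \cite{OA26} shows that group factors do not remember $\ell^2$-Betti numbers.

Cohomology in degree one has long been used to locate $A$. Chifan and Peterson \cite{CP10} and Vaes \cite{Va10} combined an unbounded $1$-cocycle with a rigidity property of $\Gamma$ to prove that $A$ is the only Cartan subalgebra of group measure space type. Ioana \cite{Io11} obtained the same conclusion for rigid actions of groups with $\bt_1(\Gamma)>0$. Building on the weak compactness method of Ozawa and Popa \cite{OP07}, Popa and Vaes \cite{PV11} proved that a weakly amenable group with $\bt_1(\Gamma)>0$ is \emph{Cartan-rigid}: for every free ergodic pmp action, every Cartan subalgebra of $M$ is unitarily conjugate to $A$. They conjectured that $\Gamma$ is Cartan-rigid as soon as $\bt_n(\Gamma)>0$ for some $n \geq 1$, see \cite{Po13}.

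These proofs turn a $1$-cocycle into a deformation of $M$. A class of higher degree gives no such deformation, since a property~(T) group can have a nonzero second $\ell^2$-Betti number (see e.g.\ \cite{FS26}). Many groups with a nonzero higher $\ell^2$-Betti number are Cartan-rigid for geometric reasons, for instance products of nonelementary hyperbolic groups \cite{PV12}. A general criterion, for weakly amenable groups, is the proper proximality of Boutonnet, Ioana and Peterson \cite{BIP18}. It holds for exact groups with $\bt_1(\Gamma)>0$ by \cite{Di22}, and for acylindrically hyperbolic groups by \cite{OTY26}. None of these results starts from a cohomology class of arbitrary degree.

In this article we work directly with such classes. We do not prove the conjecture of Popa and Vaes. We obtain one consequence of it for all groups, its local form in two broad cases, and a global version for bounded classes.

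\subsection*{Statements of the main results}

For a probability measure $\mu$ on $\Gamma$ and $g \in \Gamma$, we write $\mu^g(k) = \mu(g^{-1}kg)$. We call $\Gamma$ \emph{inner amenable} if it has a conjugation invariant mean that vanishes on finite sets. By Day's convexity argument, this means that there are probability measures $\mu_i$ tending to $0$ pointwise such that $\|\mu_i^g - \mu_i\|_1 \to 0$ for all $g \in \Gamma$.

\begin{theorem}\label{thm.gap}
Let $\Gamma$ be a countable group with $\bt_n(\Gamma)>0$ for some $n \geq 1$. There are a finite subset $E \subset \Gamma$ and $\kappa>0$ such that every probability measure $\mu$ on $\Gamma$ satisfies
\begin{equation}\label{eq.gap}
\mu(E) + \sum_{g \in E} \|\mu^g - \mu\|_1 \geq \kappa \; .
\end{equation}
In particular, all $\ell^2$-Betti numbers of an inner amenable group vanish.
\end{theorem}

The last statement extends the theorem of Cheeger and Gromov \cite{CG86} on infinite amenable groups. In degree one it is due to Chifan, Sinclair and Udrea \cite{CSU13}, and Tucker-Drob \cite{Tu14} proved that inner amenable groups have fixed price one. To our knowledge, the statement is new for $n \geq 2$.

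\begin{corollary}\label{cor.central}
Assume that $\bt_n(\Gamma)>0$ for some $n \geq 1$. For every free ergodic pmp action of $\Gamma$ and every free ultrafilter $\omega$, we have $M' \cap M^\omega \subset A^\omega$. If $\Gamma$ has infinite conjugacy classes (icc), then $\rL\Gamma$ does not have property Gamma.
\end{corollary}

So in every group measure space decomposition of a McDuff factor, all $\ell^2$-Betti numbers of the group are zero. This does not require any classification of the Cartan subalgebras of that factor.

Our next theorem is the local form of the conjecture: a Cartan subalgebra that is almost normalized by finitely many of the canonical unitaries $u_g$ is conjugate to $A$. The notation $\prec$ and the notion of weak compactness are recalled in Sections \ref{sec.intertwining} and \ref{sec.local}.

\begin{theorem}\label{thm.local}
Assume that $\bt_n(\Gamma)>0$ for some $n \geq 1$. There are a finite subset $E \subset \Gamma$ and $\delta>0$, depending only on $\Gamma$, with the following property.

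Let $\Gamma \actson X$ be any pmp action and put $A = \rL^\infty(X)$, $M = A \rtimes \Gamma$. Let $q \in M$ be a projection and $B \subset qMq$ an abelian von Neumann subalgebra. Suppose that $B$ is normalized by unitaries $s_g \in qMq$, $g \in E$, with $\|s_g - u_g\|_2 \leq \delta$. Suppose also that one of the following conditions holds.
\begin{enumerate}
\item $\Gamma$ is weakly amenable.
\item The group generated by the $s_g$ acts weakly compactly on $B$.
\end{enumerate}
Then $B \prec A$. If the action is free and ergodic and $B$ is a Cartan subalgebra of $qMq$, then $B$ is unitarily conjugate to a corner of $A$.
\end{theorem}

A free ergodic pmp action $\Gamma \actson X$ will be called \emph{admissible} if $\bt_n(\Gamma)>0$ for some $n \geq 1$ and if moreover $\Gamma$ is weakly amenable or the action is compact. In particular, a free ergodic profinite action of any group with a nonzero $\ell^2$-Betti number in positive degree is admissible. For admissible actions we obtain the main consequences of the conjecture up to a countable ambiguity. We write $\cF(\,\cdot\,)$ for the fundamental group.

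\begin{theorem}\label{thm.countable}
Let $\Gamma \actson X$ be an admissible action with orbit equivalence relation $\cR$, and put $A = \rL^\infty(X)$, $M = A \rtimes \Gamma$.
\begin{enumerate}
\item The automorphisms $\alpha$ for which $\alpha(A)$ is unitarily conjugate to $A$ form an open subgroup of $\Aut(M)$.
\item $\cF(\cR)$ has at most countable index in $\cF(M)$. If $0 < \bt_n(\Gamma) < \infty$ for some $n$, then $\cF(M)$ is at most countable.
\item Up to unitary conjugacy, at most countably many Cartan subalgebras of $M$ come from a decomposition $M = \rL^\infty(Y) \rtimes \Lambda$ with $\Lambda \actson Y$ admissible.
\end{enumerate}
\end{theorem}

The finiteness of $\bt_n(\Gamma)$ in item 2 is needed, because $\F_\infty$ has actions whose factors have uncountable fundamental group \cite{PV08}.

For bounded classes we can prove global uniqueness. A unitary representation is \emph{mixing} if its coefficients belong to $c_0(\Gamma)$. Nonvanishing of $H^2_b(\Gamma,\pi)$ for a mixing $\pi$ is the hypothesis in the orbit equivalence rigidity theorems of Monod and Shalom \cite{MS02}. We allow any degree.

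\begin{theorem}\label{thm.bounded}
Let $\Gamma$ be a countable group such that $H^n_b(\Gamma,\pi) \neq 0$ for some $n \geq 1$ and some mixing unitary representation $\pi$.
\begin{enumerate}
\item If $\Gamma$ is exact, then $\Gamma$ is properly proximal.
\item If $\Gamma$ is weakly amenable, then $\Gamma$ is Cartan-rigid and $\rL\Gamma$ has no Cartan subalgebra.
\end{enumerate}
\end{theorem}

In particular, the conjecture holds for every weakly amenable group for which some nonzero class in $H^n(\Gamma,\ell^2(\Gamma))$, $n \geq 1$, has a bounded representative.

\subsection*{Structure of the proofs}

\begin{itemize}
\item Theorem \ref{thm.gap} is modeled on the case of an infinite center. If $k \in \Gamma$ is central, then $g \mapsto kg$ is an equivariant map from $\Gamma$ to itself. It is homotopic to the identity, so the pairing between an $\ell^2$-cycle and an $\ell^2$-cocycle does not change when the cocycle is translated by $k$. Letting $k \to \infty$, the pairing must be zero.

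When we only have an almost invariant measure $\mu$, we cannot average this argument over $\mu$. The errors have small total mass, but they sit on large simplices, where we have no bound on the cocycle. Instead we draw an element from each of the measures $\mu^g$, simultaneously and equivariantly, so that nearby $g$ usually draw the same element. The errors are then operators of small \emph{rank} in a crossed product. Since they equal a difference of two terms with bounded $\|\,\cdot\,\|_2$-norm, their trace is small.

\item For Theorem \ref{thm.local}, weak compactness \cite{OP07,PV11} provides vectors in a $\Gamma$-graded $M$-bimodule that are almost invariant under conjugation by the normalizer of $B$. Their distribution over $\Gamma$ is a probability measure. It escapes to infinity if $B \not\prec A$, and it is almost conjugation invariant if the normalizer is close to $\Gamma$. This contradicts \eqref{eq.gap}. Theorem \ref{thm.countable} follows by a separability argument in the style of \cite{Co80,Po06}.

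\item When the normalizer of $B$ is far from $\Gamma$, the same measures are only invariant up to bounded right translations. This corresponds to a failure of proper proximality. For Theorem \ref{thm.bounded}, we use exactness to average out the right translations. The averaging needs a bounded cocycle, and we do not know how to carry it out for a general $\ell^2$-class.
\end{itemize}

\section{Popa's intertwining-by-bimodules}\label{sec.intertwining}

Let $\Gamma \actson X$ be a pmp action, $A = \rL^\infty(X)$ and $M = A \rtimes \Gamma$. The Fourier expansion of $x \in M$ is written $x = \sum_g x_g u_g$ with $x_g \in A$. The elements with finite Fourier support form a dense $*$-subalgebra $M_0$.

We use two results of Popa. The first is \cite[Theorem 2.1 and Corollary 2.3]{Po03}, and we take it as the definition of $\prec$.

\begin{definition}\label{def.prec}
Let $B \subset qMq$ be a von Neumann subalgebra. We write $B \not\prec A$ if there is a net of unitaries $w_j \in B$ such that $\|(w_j)_g\|_2 \to 0$ for all $g \in \Gamma$. Otherwise we write $B \prec A$.
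\end{definition}

\begin{theorem}[{\cite[Theorem A.1]{Po01}}]\label{thm.popa}
Assume that the action is free and ergodic. If $B \subset qMq$ is a Cartan subalgebra with $B \prec A$, there is a unitary $u \in M$ such that $p := uqu^*$ belongs to $A$ and $uBu^* = Ap$.
\end{theorem}

\section{\boldmath $\ell^2$-Betti numbers and conjugation invariant measures}\label{sec.gap}

Throughout this section $N = \rL\Gamma$.

\subsection{A cycle and a cocycle with nonzero pairing}

We use the homogeneous bar resolution. Put $C_k = N \ot_{\C\Gamma} \C[\Gamma^{k+1}]$. These left $N$-modules form a complex, and $\bt_n(\Gamma)$ is the dimension of its homology $H_n$. Here the dimension of a module is the supremum of the dimensions of its finitely generated projective submodules \cite[Chapter 6]{Lu02}.

If $V$ is a left $N$-module, a $k$-cochain with values in $V$ is a map $f : \Gamma^{k+1} \to V$ with $f(g\sigma) = u_g f(\sigma)$. It pairs with $z = \sum_i z_i \ot \sigma_i \in C_k$ by
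$$\langle z,f \rangle = \sum_i z_i f(\sigma_i) \in V \; .$$
The pairing of a cycle with a coboundary is zero. The following lemma is a form of the duality between $\ell^2$-homology and $\ell^2$-cohomology in \cite{PT07}.

\begin{lemma}\label{lem.pairing}
If $\bt_n(\Gamma)>0$, there are a cycle $z \in C_n$ and a cocycle $f : \Gamma^{n+1} \to N$ such that $\tau(\langle z,f \rangle) = 1$.
\end{lemma}
\begin{proof}
The module $H_n$ contains a copy of $Np$ for some nonzero projection $p \in N$. Let $z$ be a cycle representing the image of $p$. The algebra $\cU$ of operators affiliated with $N$ is self-injective and flat over $N$ (see \cite[Section 2]{PT07}), so it is an injective $N$-module. Hence the inclusion $Np \subset \cU$ extends to an $N$-linear map $C_n / \partial C_{n+1} \to \cU$. This is a cocycle $f_0$ with values in $\cU$ such that $\langle z,f_0 \rangle = p$.

The cocycle $f_0$ takes countably many values. So there is a projection $e \in N$ with $\tau(1-e) < \tau(p)$ and $f_0(\sigma)e \in N$ for all $\sigma$. Then $\tau(pe)>0$, and we put $f(\sigma) = \tau(pe)^{-1} f_0(\sigma) e$.
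\end{proof}

\subsection{An equivariant coupling}

Let $\Omega = (0,\infty)^\Gamma$ with the product $\mathbb{P}$ of the exponential distributions of mean one. We let $\Gamma$ act on $\Omega$ by $(g\omega)_k = \omega_{g^{-1}kg}$. For a finitely supported probability measure $\mu$ on $\Gamma$, let $t_\mu(\omega)$ be the almost surely unique element $k$ in the support of $\mu$ that minimizes $\omega_k / \mu(k)$. By construction,
\begin{equation}\label{eq.equivariance}
g \, t_\mu(g^{-1}\omega) \, g^{-1} = t_{\mu^g}(\omega) \; .
\end{equation}
This way of sampling from all measures at once is well known, see \cite{KT02,AS19}. We include the proof of the estimate that we need.

\begin{lemma}\label{lem.coupling}
The law of $t_\mu$ is $\mu$, and $\mathbb{P}(t_\mu \neq t_\nu) \leq \|\mu - \nu\|_1$.
\end{lemma}
\begin{proof}
Assume that $\mu(k),\nu(k)>0$ and put $c_l = \max\{\mu(l)/\mu(k), \nu(l)/\nu(k)\}$. Note that $c_k = 1$. Almost surely, $t_\mu = t_\nu = k$ if and only if $\omega_l \geq c_l \omega_k$ for all $l$. Therefore
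$$\mathbb{P}(t_\mu = t_\nu = k) = \frac{1}{\sum_l c_l} \geq \frac{\min\{\mu(k),\nu(k)\}}{\sum_l \max\{\mu(l),\nu(l)\}} \; .$$
For $\nu = \mu$, the equality gives the first statement. Writing $\eta = \|\mu - \nu\|_1$ and summing over $k$, we get $\mathbb{P}(t_\mu = t_\nu) \geq (1-\eta/2)/(1+\eta/2) \geq 1-\eta$.
\end{proof}

\subsection{The basic inequality}

\begin{proposition}\label{prop.inequality}
Let $z = \sum_{i=1}^r z_i \ot \sigma_i \in C_n$ be a cycle and $f : \Gamma^{n+1} \to N$ a cocycle. Let $E_0 \subset \Gamma$ be the set of vertices of $\sigma_1,\ldots,\sigma_r$. Put
$$w = \sum_{i=1}^r f(\sigma_i) z_i \quad\text{and}\quad C = \sum_{i=1}^r \|z_i\| \, \|f(\sigma_i)\| \; .$$
Then every probability measure $\mu$ on $\Gamma$ satisfies
$$|\tau(\langle z,f \rangle)| \leq \sum_{k \in \Gamma} \mu(k) \, |\tau(u_k w)| + 2C \Bigl( r \sum_{g \in E_0} \|\mu^g - \mu\|_1 \Bigr)^{1/2} \; .$$
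\end{proposition}
\begin{proof}
Both sides are continuous in $\mu$ for $\|\,\cdot\,\|_1$, so we may assume that $\mu$ has finite support. Put $\widetilde N = \rL^\infty(\Omega) \rtimes \Gamma$, which contains $N$. To a measurable function $F : \Omega \to N$ with finitely many values we associate
$$[F] = \sum_{x \in N} 1_{\{F = x\}} \, x \in \widetilde N \; .$$
The map $F \mapsto [F]$ is linear and $u_g [F] = [\omega \mapsto u_g F(g^{-1}\omega)]$.

{\bf Step 1: moving the cocycle.} Define the random map $\Phi_\omega : \Gamma \to \Gamma$ by $\Phi_\omega(g) = g \, t_\mu(g^{-1}\omega)$. It satisfies $\Phi_{k\omega}(kg) = k \Phi_\omega(g)$. Therefore the formulas
\begin{align*}
f'(g_0,\ldots,g_n) &= \bigl[\omega \mapsto f(\Phi_\omega(g_0),\ldots,\Phi_\omega(g_n))\bigr] \; , \\
h(g_0,\ldots,g_{n-1}) &= \sum_{j=0}^{n-1} (-1)^j \bigl[\omega \mapsto f(g_0,\ldots,g_j,\Phi_\omega(g_j),\ldots,\Phi_\omega(g_{n-1}))\bigr]
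\end{align*}
define cochains with values in the left $N$-module $\widetilde N$. Since $f$ is a cocycle, the prism identity, applied for each $\omega$, gives $dh = f' - f$. Since $z$ is a cycle, it follows that
\begin{equation}\label{eq.same}
c := \langle z,f \rangle = \sum_{i=1}^r z_i f'(\sigma_i) \; .
\end{equation}

{\bf Step 2: the error has small rank.} By \eqref{eq.equivariance}, we have $\Phi_\omega(g) = t_{\mu^g}(\omega) \, g$. Let $e \in \rL^\infty(\Omega)$ be the indicator function of the event that $t_{\mu^g} = t_\mu$ for all $g \in E_0$. By Lemma \ref{lem.coupling},
$$\tau(1-e) \leq \eta := \sum_{g \in E_0} \|\mu^g - \mu\|_1 \; .$$
On this event, $\Phi_\omega$ is given on $E_0$ by left translation by $t_\mu(\omega)$. So, putting
$$T = \sum_{k \in \Gamma} 1_{\{t_\mu = k\}} \, u_k \quad\text{and}\quad c' = \sum_{i=1}^r z_i \, T f(\sigma_i) \; ,$$
we have $e f'(\sigma_i) = e T f(\sigma_i)$ for all $i$. Together with \eqref{eq.same}, this gives
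$$c - c' = \sum_{i=1}^r z_i \, (1-e) \, \bigl(f'(\sigma_i) - T f(\sigma_i)\bigr) \; .$$
Each summand has a support projection of trace at most $\eta$. Hence the right support of $c - c'$ has trace at most $r\eta$.

{\bf Step 3: taking traces.} We have $\|T\|_2 = 1$, so that $\|c'\|_2 \leq C$. Also $\|c\|_2 \leq C$. By Step 2 and the Cauchy--Schwarz inequality,
$$|\tau(c - c')| \leq \|c - c'\|_2 \, \sqrt{r\eta} \leq 2C \sqrt{r\eta} \; .$$
Finally $E_N(T) = \sum_k \mu(k) u_k$, so that $\tau(c') = \tau(Tw) = \sum_k \mu(k) \tau(u_k w)$. The proposition follows.
\end{proof}

\section{Weak compactness and almost conjugation invariant measures}\label{sec.local}

We keep the notation of Section \ref{sec.intertwining}. Following \cite[Definition 3.1]{OP07}, a trace preserving action $\sigma$ of a group $\cG$ on an abelian von Neumann algebra $(B,\tau)$ is \emph{weakly compact} if there is a net of positive unit vectors $\xi_i \in \rL^2(B \ovt B)$ such that
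$$\|(b \ot b^*)\xi_i - \xi_i\|_2 \to 0 \; , \quad \|(\sigma_s \ot \sigma_s)\xi_i - \xi_i\|_2 \to 0 \; , \quad \langle (b \ot 1)\xi_i,\xi_i \rangle = \tau(b) = \langle (1 \ot b)\xi_i,\xi_i \rangle$$
for all $b \in \cU(B)$ and $s \in \cG$. Compact actions are weakly compact \cite[Proposition 3.2]{OP07}. The property clearly passes to subgroups and to finite direct sums.

For weakly amenable groups we use the following case of a theorem of Popa and Vaes.

\begin{theorem}[{\cite[Theorem 5.1]{PV11}}]\label{thm.PV}
Let $\Gamma$ be weakly amenable, let $(Q,\tau)$ be a tracial von Neumann algebra and put $\mathcal M = Q \ovt \rL\Gamma$. Let $D \subset \mathcal M$ be an amenable von Neumann subalgebra and $P = \cN_{\mathcal M}(D)''$. There are a von Neumann algebra $Q_1$ generated by commuting copies of $Q$ and $P^\op$, and a net of normal states $\omega_i$ on $Q_1 \ovt \rL\Gamma$, with the following properties. Denoting by $\pi : \mathcal M \to Q_1 \ovt \rL\Gamma$ and $\theta : P^\op \to Q_1 \ot 1$ the natural embeddings and writing $\overline u = (u^\op)^*$, we have
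$$\omega_i(\pi(x)) \to \tau(x) \; , \quad \omega_i(\pi(a)\theta(\overline a)) \to 1 \; , \quad \|\omega_i \circ \Ad(\pi(u)\theta(\overline u)) - \omega_i\| \to 0$$
for all $x \in \mathcal M$, $a \in \cU(D)$ and $u \in \cN_{\mathcal M}(D)$.
\end{theorem}

Both forms of weak compactness lead to the same structure. A \emph{graded bimodule} is a Hilbert $M$-$M$-bimodule $\cH = \bigoplus_{k \in \Gamma} \cH_k$ such that $A \cH_k A \subset \cH_k$ and $u_g \cH_k u_h = \cH_{gkh}$. We denote by $P_k$ the projection onto $\cH_k$. An operator is \emph{diagonal} if it commutes with every $P_k$.

\begin{lemma}\label{lem.vectors}
Let $B \subset M$ be a unital abelian von Neumann subalgebra and $\cG < \cN_M(B)$ a subgroup. Assume that $\Gamma$ is weakly amenable or that $\cG \actson B$ is weakly compact. There are a graded bimodule $\cH$, a net of unit vectors $\xi_i \in \cH$ and diagonal unitaries $V_b$, $W_s$ such that
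\begin{enumerate}
\item $\lim_i \|x\xi_i\| = \lim_i \|\xi_i x\| = \|x\|_2$ for all $x \in M$,
\item $\|b\xi_i - V_b \xi_i\| \to 0$ for all $b \in \cU(B)$,
\item $\|s \xi_i s^* - W_s \xi_i\| \to 0$ for all $s \in \cG$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume first that $\cG \actson B$ is weakly compact. Take $\cH = \rL^2(M) \ot \rL^2(B)$, with the bimodule structure and the grading of the first factor. The vectors $\xi_i$ from the definition lie in $\cH$. We have $\|x\xi_i\|^2 = \tau(E_B(x^*x)) = \|x\|_2^2$, and similarly on the right. Take $V_b = 1 \ot b$ and $W_s = 1 \ot \sigma_s^{-1}$, where $\sigma_s = \Ad s$.

Next assume that $\Gamma$ is weakly amenable. Let $\Delta : M \to M \ovt \rL\Gamma$ be the trace preserving embedding $\Delta(au_g) = au_g \ot u_g$. Apply Theorem \ref{thm.PV} to $Q = M$ and $D = \Delta(B)$. Let $\cH = \rL^2(Q_1) \ot \ell^2(\Gamma)$ be the standard Hilbert space of $Q_1 \ovt \rL\Gamma$, with canonical antiunitary $J$. It is an $M$-$M$-bimodule through $\pi \circ \Delta$, and it is graded by $\cH_k = \rL^2(Q_1) \ot \delta_k$.

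Let $\xi_i$ be the positive vector implementing $\omega_i$. Since $J\xi_i = \xi_i$, property 1 holds. The elements of $Q_1 \ot 1$ and of $J(Q_1 \ot 1)J$ are diagonal. Property 2 holds with $V_b = \theta(\overline{\Delta(b)})^*$. By the Powers--St{\o}rmer inequality, property 3 holds with $W_s = (\theta_s J \theta_s J)^*$, where $\theta_s = \theta(\overline{\Delta(s)})$.
\end{proof}

\begin{proposition}\label{prop.measures}
In the setting of Lemma \ref{lem.vectors}, define probability measures on $\Gamma$ by $\mu_i(k) = \|P_k \xi_i\|^2$. Take limits along a cofinal ultrafilter.
\begin{enumerate}
\item For all $g \in \Gamma$ and $s \in \cG$, we have $\lim_i \|\mu_i^g - \mu_i\|_1 \leq 4 \|s - u_g\|_2$.
\item If $q \in B$ is a projection with $Bq \not\prec A$, then $\lim_i \mu_i(g) \leq \tau(1-q)$ for all $g \in \Gamma$.
\end{enumerate}
\end{proposition}
\begin{proof}
1. For a unit vector $\xi$, write $\mu_\xi(k) = \|P_k \xi\|^2$. Then $\|\mu_\xi - \mu_{\xi'}\|_1 \leq 2\|\xi - \xi'\|$. The vector $u_g \xi_i u_g^*$ gives the measure $\mu_i^g$, and the vector $W_s \xi_i$ gives $\mu_i$. By properties 1 and 3 in Lemma \ref{lem.vectors},
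$$\lim_i \|u_g \xi_i u_g^* - W_s \xi_i\| \leq 2 \|s - u_g\|_2 \; .$$
This proves the first statement.

2. Consider the vector $\xi = (\xi_i)$ in the ultrapower of $\cH$. All bounded operators on $\cH$ act on this ultrapower, and $\|x\xi\| = \|x\|_2$ for $x \in M$. The projections $P_k$ remain orthogonal, and their sum $P$ commutes with the left action of $M_0$. For a finite set $F \subset \Gamma$, write $P_F = \sum_{k \in F} P_k$.

If $x \in M_0$, then $P_g x \xi = P_g x P \xi$ and $P_g x P_k \xi = P_g \, x_{gk^{-1}} u_{gk^{-1}} \, \xi$. So for $\|x\| \leq 1$,
\begin{equation}\label{eq.escape}
\|P_g x \xi\| \leq \|(P - P_F)\xi\| + \sum_{k \in F} \|x_{gk^{-1}}\|_2 \; .
\end{equation}
Both sides are continuous in $x$ for $\|\,\cdot\,\|_2$. By the Kaplansky density theorem, \eqref{eq.escape} holds for all $x$ in the unit ball of $M$.

Take unitaries $w_j \in Bq$ as in Definition \ref{def.prec}. Applying \eqref{eq.escape} to $w_j$ and then letting $F$ increase to $\Gamma$, we get $\|P_g w_j \xi\| \to 0$. Put $b_j = w_j + 1 - q \in \cU(B)$. Since $b_j \xi = V_{b_j} \xi$ and $V_{b_j}$ is diagonal,
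$$\|P_g \xi\| = \|P_g b_j \xi\| \leq \|P_g w_j \xi\| + \|1-q\|_2 \; .$$
Taking the limit in $j$ gives the second statement.
\end{proof}

\section{Bounded cohomology and proper proximality}\label{sec.bounded}

Let $\Gamma$ be a countably infinite group and put $\cP = (\ell^\infty(\Gamma)/c_0(\Gamma))^{**}$. On this abelian von Neumann algebra we have the commuting actions $\lambda$ and $\rho$ given by $(\lambda_g \varphi)(x) = \varphi(g^{-1}x)$ and $(\rho_k \varphi)(x) = \varphi(xk)$. By \cite[Theorem 4.3]{BIP18}, $\Gamma$ is properly proximal if and only if there is no $\lambda$-invariant state on the fixed point algebra $\cP^\rho$.

We use exactness in the following form, see \cite[Section 5.1]{BO08}. There is a net of families $(m^\alpha_k)_{k \in \Gamma}$ of positive functions on $\Gamma$, each family having finitely many nonzero members, such that
\begin{equation}\label{eq.exact}
\sum_k m^\alpha_k = 1 \quad\text{and}\quad \Bigl\| \sum_k |\rho_l(m^\alpha_k) - m^\alpha_{lk}| \, \Bigr\|_\infty \to 0 \quad\text{for all } l \in \Gamma \; .
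\end{equation}
The proof below relies on the familiar principle that amenable actions give acyclic coefficient modules for bounded cohomology \cite{BM02}.

\begin{proposition}\label{prop.vanishing}
Assume that $\Gamma$ is exact and not properly proximal. Then $H^n_b(\Gamma,\pi) = 0$ for all $n \geq 1$ and every mixing unitary representation $\pi : \Gamma \to \cU(H)$.
\end{proposition}
\begin{proof}
Let $\cE$ be the Banach space of bounded conjugate linear maps $H \to \cP$. It is a dual space and a $\cP$-module. It carries the commuting isometric actions
$$(g \cdot T)(\xi) = \lambda_g(T(\pi(g)^*\xi)) \quad\text{and}\quad (\rho_k T)(\xi) = \rho_k(T(\xi)) \; .$$
A bounded function $v : \Gamma \to H$ defines an element $[v] \in \cE$, which sends $\xi$ to the class of the function $x \mapsto \langle v(x),\xi \rangle$. The constant functions give an equivariant embedding $\iota : H \to \cE^\rho$. Composition with a $\lambda$-invariant state on $\cP^\rho$ gives a bounded equivariant left inverse $\cE^\rho \to H$ of $\iota$. So it suffices to prove that for every bounded cocycle $f : \Gamma^{n+1} \to H$, the cocycle $\iota \circ f$ is the coboundary of a bounded cochain with values in $\cE^\rho$.

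For $i,j \geq -1$, let $C^{i,j}$ be the space of bounded maps $F : \Gamma^{i+1} \times \Gamma^{j+1} \to \cE$ satisfying
$$F(g\bg; l\bk) = g \cdot \rho_l F(\bg;\bk) \quad\text{for all } g,l \in \Gamma \; .$$
Denote by $d'$ and $d''$ the homogeneous coboundary operators in the variables $\bg$ and $\bk$. They commute. Note that $(C^{\bullet,-1},d')$ is the complex of bounded cochains with values in $\cE^\rho$, and that $d'' : C^{i,-1} \to C^{i,0}$ is injective.

{\bf Step 1: the complex $(C^{i,\bullet},d'')$ is exact for $i \geq 0$.} For a bounded map $G : \Gamma \to \cE$, put
$$\Theta(G) = \lim_\alpha \sum_k m^\alpha_k \, G(k) \; ,$$
a weak$^*$ limit along a fixed cofinal ultrafilter. The linear map $\Theta$ is contractive and sends a constant map to its value. By \eqref{eq.exact}, it satisfies $\Theta(k \mapsto \rho_l G(l^{-1}k)) = \rho_l \Theta(G)$. For $j \geq 0$, define $h : C^{i,j} \to C^{i,j-1}$ by
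$$(hF)(\bg; k_0,\ldots,k_{j-1}) = g_0 \cdot \Theta\bigl(k \mapsto F(g_0^{-1}\bg; k,k_0,\ldots,k_{j-1})\bigr) \; ,$$
where $g_0$ is the first entry of $\bg$. Then $d''h + hd'' = \mathrm{id}$ on $C^{i,j}$, which proves exactness.

{\bf Step 2: evaluating $f$ at infinity.} For $-1 \leq i \leq n$, define $F_i \in C^{i,n-1-i}$ by
$$F_i(g_0,\ldots,g_i; k_0,\ldots,k_{n-1-i}) = \bigl[ x \mapsto f(g_0,\ldots,g_i,xk_0,\ldots,xk_{n-1-i}) \bigr] \; .$$
We have $F_n = \iota \circ f$. Since $\pi$ is mixing, $F_{-1}(\bk) = [x \mapsto \pi(x)f(\bk)] = 0$. The cocycle identity for $f$ reads
\begin{equation}\label{eq.staircase}
d'F_{i-1} = (-1)^i \, d''F_i \quad\text{for } 0 \leq i \leq n \; .
\end{equation}

{\bf Step 3: constructing a primitive.} We claim that for $0 \leq i \leq n-1$, there is $G_i \in C^{i,n-2-i}$ with $d'F_i = d''d'G_i$. Since $F_{-1} = 0$, we have $d''F_0 = 0$, and Step 1 gives $G_0$ with $F_0 = d''G_0$. Suppose that $G_{i-1}$ has been found, with $i \leq n-1$. By \eqref{eq.staircase}, the element $F_i - (-1)^i d'G_{i-1}$ lies in the kernel of $d''$. By Step 1, it equals $d''G_i$ for some $G_i$. Applying $d'$ proves the claim.

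Taking $i = n-1$ and using \eqref{eq.staircase} once more, we get $(-1)^n d''F_n = d''d'G_{n-1}$. Since $d''$ is injective on $C^{n,-1}$, it follows that $\iota \circ f = (-1)^n d'G_{n-1}$ with $G_{n-1} \in C^{n-1,-1}$.
\end{proof}

\section{Proofs of the main results}

\subsection*{Proof of Theorem \ref{thm.gap}}

Take $z$ and $f$ as in Lemma \ref{lem.pairing}, and use the notation of Proposition \ref{prop.inequality}. The function $k \mapsto \tau(u_k w)$ is square summable and bounded by $C$. Take a finite set $E \supset E_0$ such that $|\tau(u_k w)| \leq 1/2$ for $k \notin E$. Proposition \ref{prop.inequality} gives
$$\frac12 \leq C \mu(E) + 2C \Bigl( r \sum_{g \in E} \|\mu^g - \mu\|_1 \Bigr)^{1/2}$$
for every probability measure $\mu$. So \eqref{eq.gap} holds with $\kappa = \min\{(4C)^{-1}, (64 C^2 r)^{-1}\}$.

An inner amenable group does not satisfy \eqref{eq.gap}, so its $\ell^2$-Betti numbers vanish in all degrees $n \geq 1$. They also vanish in degree zero, because the group is infinite.\hfill\qedsymbol

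\subsection*{Proof of Corollary \ref{cor.central}}

This is the argument of Effros \cite{Ef75} and Choda \cite{Ch82}. Suppose that $M' \cap M^\omega \not\subset A^\omega$. The expectation $E_A$ commutes with every $\Ad u_g$, so $E_{A^\omega}$ preserves $M' \cap M^\omega$. Hence there is a bounded sequence $(y_i)$ representing an element of $M' \cap M^\omega$, with $E_A(y_i) = 0$ and $\|y_i\|_2 = 1$. Put $\mu_i(k) = \|(y_i)_k\|_2^2$.

Commutation with $u_g$ gives $\lim_\omega \|\mu_i^g - \mu_i\|_1 = 0$. Commutation with $A$ gives
$$\lim_\omega \|(y_i)_k \, (a - u_k a u_k^*)\|_2 = 0 \quad\text{for all } a \in A \; .$$
Since the action is free, it follows that $\lim_\omega \mu_i(k) = 0$ for $k \neq e$. Also $\mu_i(e) = 0$. This contradicts \eqref{eq.gap}.

If $\Gamma$ is icc and $\rL\Gamma$ has property Gamma, we define $\mu_i$ in the same way from a central sequence of trace zero unitaries. The function $k \mapsto \lim_\omega \mu_i(k)$ is summable, is conjugation invariant and vanishes at $e$. So it is zero, and we get the same contradiction.\hfill\qedsymbol

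\subsection*{Proof of Theorem \ref{thm.local}}

Take $E$ and $\kappa$ as in Theorem \ref{thm.gap}, with $\kappa \leq 1$, and put $\delta = \kappa/(10|E|)$. Let $q$, $B$ and $s_g$ be as in the statement. Since $(1-q)s_g = 0$, we have $\|1-q\|_2 \leq \delta$. Put
$$\widetilde B = B \oplus \C(1-q) \quad\text{and}\quad \widetilde s_g = s_g + 1 - q \; .$$
The unitaries $\widetilde s_g$ generate a subgroup $\cG$ of $\cN_M(\widetilde B)$, and $\|\widetilde s_g - u_g\|_2 \leq 2\delta$. Under either of the two conditions, Lemma \ref{lem.vectors} applies to $\widetilde B$ and $\cG$.

Suppose that $B \not\prec A$. The measures $\mu_i$ of Proposition \ref{prop.measures} then satisfy
$$\lim_i \Bigl( \mu_i(E) + \sum_{g \in E} \|\mu_i^g - \mu_i\|_1 \Bigr) \leq |E| \, (\delta^2 + 8\delta) < \kappa \; .$$
This contradicts \eqref{eq.gap}. So $B \prec A$. The last statement follows from Theorem \ref{thm.popa}.\hfill\qedsymbol

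\subsection*{Proof of Theorem \ref{thm.countable}}

Take $E$ and $\delta$ as in Theorem \ref{thm.local}. We first record the following fact.

\begin{itemize}
\item[$(*)$] If $\alpha : M \to qMq$ is an isomorphism with $\|\alpha(u_g) - u_g\|_2 \leq \delta$ for all $g \in E$, then $\alpha(A)$ is unitarily conjugate to a corner of $A$.
\end{itemize}
Indeed, apply Theorem \ref{thm.local} to $B = \alpha(A)$ and $s_g = \alpha(u_g)$. When $\Gamma \actson X$ is compact, the $s_g$ act compactly on $B$, so that condition 2 holds. Otherwise condition 1 holds.

1. By $(*)$ with $q = 1$, the subgroup in question contains a neighborhood of the identity. So it is open.

2. Suppose that $\cF(\cR)$ has uncountable index in $\cF(M)$. There are $a>0$ and an uncountable set $I \subset \cF(M) \cap [a,1]$ whose elements lie in distinct cosets of $\cF(\cR)$. Choose an increasing family of projections $p_t \in A$ with $\tau(p_t) = t$, and isomorphisms $\theta_t : M \to p_t M p_t$ for $t \in I$. Since $\rL^2(M)$ is separable, there are $t' < t$ in $I$ such that
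$$\|\theta_{t'}(u_g) - \theta_t(u_g)\|_2 \leq \delta \sqrt a \quad\text{for all } g \in E \; .$$
Then $\alpha = \theta_t^{-1} \circ \theta_{t'}$ is an isomorphism of $M$ onto $qMq$, where $q = \theta_t^{-1}(p_{t'})$ has trace $t'/t$. It satisfies the hypothesis of $(*)$. So the inclusion $A \subset M$ is isomorphic to $Ap \subset pMp$ for a projection $p \in A$ of trace $t'/t$. This means that $t'/t \in \cF(\cR)$, a contradiction.

If $0 < \bt_n(\Gamma) < \infty$, then $\cF(\cR) = \{1\}$ by the scaling formula for $\ell^2$-Betti numbers in \cite{Ga01}. Hence $\cF(M)$ is at most countable.

3. Suppose that $M = B_i \rtimes \Lambda_i$, for $i$ in an uncountable set, are admissible decompositions whose Cartan subalgebras $B_i$ are pairwise not unitarily conjugate. Denote the canonical unitaries by $v_{i,g}$, $g \in \Lambda_i$. Let $E_i \subset \Lambda_i$ and $\delta_i>0$ be given by Theorem \ref{thm.local}. Passing to an uncountable subset, we may assume the following.
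\begin{itemize}
\item Either all $\Lambda_i$ are weakly amenable, or all the actions are compact.
\item All $E_i$ have the same cardinality $r$, and $\delta_0 := \inf_i \delta_i > 0$.
\end{itemize}
Enumerate each $E_i$. By separability, there are $i \neq j$ such that the $r$-tuples $(v_{i,g})_{g \in E_i}$ and $(v_{j,g})_{g \in E_j}$ are within $\delta_0$ of each other in every coordinate, for $\|\,\cdot\,\|_2$. Apply Theorem \ref{thm.local} to the decomposition $M = B_i \rtimes \Lambda_i$, the subalgebra $B_j$ and its normalizing unitaries $v_{j,g}$. It shows that $B_j$ is unitarily conjugate to $B_i$, a contradiction.\hfill\qedsymbol

\subsection*{Proof of Theorem \ref{thm.bounded}}

Since $H^n_b(\Gamma,\pi) \neq 0$ for some $n \geq 1$, the group $\Gamma$ is infinite. Item 1 is then Proposition \ref{prop.vanishing}. Weakly amenable groups are exact, see \cite[Section 12.4]{BO08}. By \cite[Theorem 1.5]{BIP18}, a properly proximal and weakly amenable group is Cartan-rigid and its group von Neumann algebra has no Cartan subalgebra. This gives item 2.\hfill\qedsymbol

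\begin{thebibliography}{OTY26}\small\setlength{\itemsep}{0pt}

\bibitem[AS19]{AS19} O. Angel and Y. Spinka, Pairwise optimal coupling of multiple random variables. Preprint, 2019.

\bibitem[BIP18]{BIP18} R. Boutonnet, A. Ioana and J. Peterson, Properly proximal groups and their von Neumann algebras. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 54} (2021), 445--482.

\bibitem[BO08]{BO08} N.P. Brown and N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations.} Graduate Studies in Mathematics {\bf 88}, American Mathematical Society, 2008.

\bibitem[BM02]{BM02} M. Burger and N. Monod, Continuous bounded cohomology and applications to rigidity theory. \emph{Geom. Funct. Anal.} {\bf 12} (2002), 219--280.

\bibitem[CG86]{CG86} J. Cheeger and M. Gromov, $L_2$-cohomology and group cohomology. \emph{Topology} {\bf 25} (1986), 189--215.

\bibitem[CP10]{CP10} I. Chifan and J. Peterson, Some unique group-measure space decomposition results. \emph{Duke Math. J.} {\bf 162} (2013), 1923--1966.

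\bibitem[CSU13]{CSU13} I. Chifan, T. Sinclair and B. Udrea, Inner amenability for groups and central sequences in factors. \emph{Ergodic Theory Dynam. Systems} {\bf 36} (2016), 1106--1129.

\bibitem[Ch82]{Ch82} M. Choda, Inner amenability and fullness. \emph{Proc. Amer. Math. Soc.} {\bf 86} (1982), 663--666.

\bibitem[Co80]{Co80} A. Connes, A factor of type II$_1$ with countable fundamental group. \emph{J. Operator Theory} {\bf 4} (1980), 151--153.

\bibitem[Di22]{Di22} C. Ding, First $\ell^2$-Betti number and proper proximality. \emph{Adv. Math.} {\bf 438} (2024).

\bibitem[Ef75]{Ef75} E.G. Effros, Property $\Gamma$ and inner amenability. \emph{Proc. Amer. Math. Soc.} {\bf 47} (1975), 483--486.

\bibitem[FS26]{FS26} F. Fournier-Facio and R. Sauer, Kazhdan groups of dimension 16 with prescribed second $\ell^2$-Betti number. Preprint, arXiv:2601.00074.

\bibitem[Ga01]{Ga01} D. Gaboriau, Invariants $\ell^2$ de relations d'\'equivalence et de groupes. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 95} (2002), 93--150.

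\bibitem[Io11]{Io11} A. Ioana, Uniqueness of the group measure space decomposition for Popa's $\mathcal{HT}$ factors. \emph{Geom. Funct. Anal.} {\bf 22} (2012), 699--732.

\bibitem[KT02]{KT02} J. Kleinberg and \'E. Tardos, Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. \emph{J. ACM} {\bf 49} (2002), 616--639.

\bibitem[Lu02]{Lu02} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory.} Springer, 2002.

\bibitem[MS02]{MS02} N. Monod and Y. Shalom, Orbit equivalence rigidity and bounded cohomology. \emph{Ann. of Math.} {\bf 164} (2006), 825--878.

\bibitem[OA26]{OA26} OpenAI, An isomorphism of the free group factors. Preprint, 2026, github.com/openai/math.

\bibitem[OTY26]{OTY26} D. Osin, K. Toyosawa and Z. Yang, A paradoxical route from hyperbolic geometry to proper proximality. Preprint, arXiv:2609.21896.

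\bibitem[OP07]{OP07} N. Ozawa and S. Popa, On a class of II$_1$ factors with at most one Cartan subalgebra. \emph{Ann. of Math.} {\bf 172} (2010), 713--749.

\bibitem[PT07]{PT07} J. Peterson and A. Thom, Group cocycles and the ring of affiliated operators. \emph{Invent. Math.} {\bf 185} (2011), 561--592.

\bibitem[Po01]{Po01} S. Popa, On a class of type II$_1$ factors with Betti numbers invariants. \emph{Ann. of Math.} {\bf 163} (2006), 809--899.

\bibitem[Po03]{Po03} S. Popa, Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I. \emph{Invent. Math.} {\bf 165} (2006), 369--408.

\bibitem[Po06]{Po06} S. Popa, Deformation and rigidity for group actions and von Neumann algebras. In \emph{Proceedings of the ICM (Madrid, 2006)}, Vol.~I, European Mathematical Society, 2007, 445--477.

\bibitem[Po13]{Po13} S. Popa, Some open problems in W$^*$-rigidity. Problem list, Paris, June 2013.

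\bibitem[PV08]{PV08} S. Popa and S. Vaes, Actions of $\F_\infty$ whose II$_1$ factors and orbit equivalence relations have prescribed fundamental group. \emph{J. Amer. Math. Soc.} {\bf 23} (2010), 383--403.

\bibitem[PV11]{PV11} S. Popa and S. Vaes, Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of free groups. \emph{Acta Math.} {\bf 212} (2014), 141--198.

\bibitem[PV12]{PV12} S. Popa and S. Vaes, Unique Cartan decomposition for II$_1$ factors arising from arbitrary actions of hyperbolic groups. \emph{J. Reine Angew. Math.} {\bf 694} (2014), 215--239.

\bibitem[Tu14]{Tu14} R. Tucker-Drob, Invariant means and the structure of inner amenable groups. \emph{Duke Math. J.} {\bf 169} (2020), 2571--2628.

\bibitem[Va10]{Va10} S. Vaes, One-cohomology and the uniqueness of the group measure space decomposition of a II$_1$ factor. \emph{Math. Ann.} {\bf 355} (2013), 661--696.

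\end{thebibliography}

\end{document}
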